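# The singular set of almost calibrated Lagrangian mean curvature flow in Calabi–Yau surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L_T$ be the limit, as a current, of a rational almost calibrated Lagrangian mean curvature flow in a Calabi–Yau surface at its first singular time. We prove that $L_T$ is a smooth immersed surface with integer multiplicities outside a closed countable set. Nothing is assumed about the multiplicity or uniqueness of tangent flows. For closed surfaces in a compact Calabi–Yau surface, the exceptional set is finite if the oscillation of the Lagrangian angle is below a universal constant, and also if all tangent flows are special Lagrangian. This settles the first half of a question of Neves in these two cases, and in general with "finite" replaced by "countable".

## 1 Introduction

### 1.1 Lagrangian mean curvature flow

Mean curvature flow in a Calabi–Yau manifold preserves the Lagrangian condition [Sm], and Thomas and Yau [TY] proposed using it to find special Lagrangian submanifolds. Singularities cannot be avoided [N3]. They occur stably even for closed surfaces whose Lagrangian angle has arbitrarily small oscillation [Sz]. The flow must therefore be continued past singular times, as in Joyce's programme [J]. Behrndt [B] showed that in dimension at least three it can be started from a Lagrangian with finitely many singular points modelled on stable special Lagrangian cones.

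A theorem of this kind is useful only if a smooth flow arrives at its singular time with isolated singularities. Whether it does is unknown even for surfaces. Neves [N2, Question 7.1] asks for a proof that, for a rational almost calibrated flow in $\mathbb C^2$, the limit $L_T$ is smooth except at finitely many points, with special Lagrangian tangent cones at these points. Han and Li [HL] conjecture a similar finiteness for symplectic mean curvature flow. Some condition on the angle is needed, since the product of a line with a curve that forms a cusp is singular along a line.

Tangent flows of such surfaces are sums of planes [N1]. Points of density one are smooth [W], and transverse planes of multiplicity one are treated in [LSS, LS, CQZ]. Two kinds of tangent flow obstruct a bound on the singular set. At a plane of higher multiplicity the local regularity theorems do not apply. At planes meeting along a line, as in the blow-down of the translators of [JLT], dimension reduction allows a whole curve of singular points.

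### 1.2 Results and overview of this paper

We prove the following for rational almost calibrated flows in any Calabi–Yau surface. The precise statement is Theorem 7.7.

*Outside a closed countable set $Y$, the current $L_T$ is locally a finite sum of smooth Lagrangian discs with integer multiplicities. The set $Y$ can accumulate only at a point where the density is at least three, some tangent flow contains two planes meeting along a line, and the oscillation of the angle exceeds a universal constant $\varepsilon_0$.*

In particular, a closed surface in a compact Calabi–Yau surface with initial angle oscillation at most $\varepsilon_0$ has only finitely many singular points at time $T$. As in Almgren's theory, a smooth disc of higher multiplicity counts as regular. We do not prove finiteness in general (see §7.4), and we do not address the second half of Neves' question.

The proof rests on the Lagrangian potential. It is a function on the flow itself, and its relation to the angle gives exact integral identities, however the sheets are connected. Section 2 collects background, and Section 3 compares the flow with a single smooth solution. Section 4 proves a unique continuation theorem: if all sheets agree to infinite order at a point, then they agree nearby at time $T$. Section 5 studies the remaining points by blow-up. Section 6 shows that they contain no continuum, because along a continuum the flow would fall apart into separate pieces. Section 7 counts them by a Riemann–Hurwitz argument.

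The result is a parabolic counterpart of the theorems of Almgren [A], Chang [C] and Rivière–Tian [RT]. For stationary varifolds, a codimension one bound on the singular set was obtained recently in [O]. We borrow the centre manifold from [A, DS], approximation by exact solutions from [BDF], the parabolic frequency from [P], and the Carleman weight from [EF]. The use of the potential together with connectedness goes back to Neves [N1], and is also central to [CQZ].

## 2 Almost calibrated flows near the singular time

### 2.1 The setting

Let $(M,J,\omega,\Omega)$ be a Calabi–Yau surface, not necessarily compact, and let $L$ be an oriented surface of finite genus $g$ without boundary. Let $F(\cdot,t):L\to M$, $0\le t<T<\infty$, be smooth Lagrangian immersions with $\partial_tF=H$. We assume that $F$ is proper on $L\times[0,t]$ for each $t<T$. The Lagrangian angle is given by $F^*\Omega=e^{i\theta}d\mu$, and it satisfies $H=J\nabla\theta$ and $(\partial_t-\Delta)\theta=0$.

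**Definition 2.1.** The flow is *almost calibrated* if $\sup|\theta|<\pi/2$. It is *rational* if there is $a_0>0$ such that $\int\omega\in a_0\mathbb Z$ for every disc in $M$ bounded by the image under $F(\cdot,0)$ of a loop in $L$.

We assume both conditions. Until §7.5 we translate time so that $T$ becomes $0$, and we put $\tau=-t$.

The domain of $F$ is called the *track*. A point of the track lies *over* a subset of spacetime if $(F,t)$ maps it there. A *piece* is a union of components of the part of the track over an open set. Each piece $\mathcal U$ is a properly immersed flow in that set, so Huisken's monotonicity formula applies to it. We use this formula with a cutoff, and with the usual ambient error terms, which tend to zero with the scale [E, W]. It gives local bounds for area ratios. Since $\iint|H|^2$ is locally finite, the time slices of $\mathcal U$ converge as $t\to0$ to an integral cycle $[\mathcal U]$. For the whole track this cycle is $L_T$. A *sub-cycle* of a slice, or of $[\mathcal U]$, is an integral cycle in an open set obtained from it by lowering multiplicities.

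In Darboux coordinates with $\omega=\sum dx_j\wedge dy_j$, the form $y\cdot dx+\theta\,dt$ is closed on the track and has periods in $a_0\mathbb Z$. So there is a *potential* $u$, with values in $\mathbb R/a_0\mathbb Z$, such that
$$du=y\cdot dx+\theta\,dt.\tag{2.1}$$

We also use the mean value inequality [E]. If $\phi\ge0$ and $(\partial_t-\Delta)\phi\le b$ for a constant $b\ge0$, then
$$\phi(\mathbf q)\le C\rho^{-4}\iint\phi\,d\mu\,dt+C\rho^2b,\tag{2.2}$$
where the integral is over the backward parabolic ball of radius $\rho$ at the point $\mathbf q$.

### 2.2 Two general estimates

**Lemma 2.2.** *Let $Z$ be an integral $2$-cycle in a Euclidean ball of radius $r$ whose centre lies in $\operatorname{spt}Z$. If some bounded closed $2$-form is at least $c>0$ on the tangent planes of $Z$, then $Z$ has mass at least $c'r^2$.*

*Proof.* Let $A(s)$ be the mass in the ball of radius $s$. Fill the boundary of this part of $Z$ using the isoperimetric inequality, and integrate the form. This gives $A\le C(A')^2$. ∎

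With the form $\operatorname{Re}\Omega$, the lemma applies to all sub-cycles (compare [N1]).

**Lemma 2.3.** *On a piece of unit size let $v,z$ be vector valued functions, with $(F,t)$ among the components of $v$, such that*
$$|z|+|\nabla v|\le C,\qquad|(\partial_t-\Delta)v|+|(\partial_t-\Delta)z|\le C(1+|\nabla z|).$$
*Then the following hold in the interior, up to $t=0$.*

(i) *Over the backward parabolic ball of small radius $\rho$ at $\mathbf q$, the set where $|v-v(\mathbf q)|\le C\rho$ has measure at least $c\rho^4$. Hence $v$ oscillates by at most $C\rho$ on any connected set over a parabolic ball of radius $\rho$. Here components of $v$ may be circle valued, with large period.*

(ii) *Suppose that for a sequence of such pieces $v$ is bounded and $(v,z)_*(d\mu\,dt)\to\mathbf m$. Then for every limit $(v_0,z_0)$ of values of $(v,z)$, the vector $z_0$ lies in the convex hull of $\{z:(v_0,z)\in\operatorname{spt}\mathbf m\}$.*

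*Proof.* If $\Phi(v,z)\ge0$ is $C^2$ and convex in $z$, then $(\partial_t-\Delta)\Phi\le C_\Phi(1+|\nabla z|)$. Also $(\partial_t-\Delta)|z|^2\le C-|\nabla z|^2$. Applying (2.2) to $\Phi+\delta|z|^2$ gives
$$\Phi(\mathbf q)\le C\rho^{-4}\iint\Phi+C\delta+C(\Phi,\delta)\rho^2.$$
For (i) take for $\Phi$ a bump function of $(v-v(\mathbf q))/\Lambda\rho$, with $\delta$ small and then $\Lambda$ large. In this case $C(\Phi,\delta)\le C_\delta(\Lambda\rho)^{-2}$. The oscillation bound follows from the upper area bound. For (ii) take $\Phi=\psi(v)\lambda(z)_+^3$, where $\psi$ is a bump function at $v_0$ and $\lambda$ is an affine function separating $z_0$ from the convex hull. ∎

### 2.3 Branches and limit cones

For $\mathbf x\in M$ put $\mathcal P_r(\mathbf x)=B_r(\mathbf x)\times(-r^2,0)$. A component of the track over $\mathcal P_r(\mathbf x)$ that accumulates at $(\mathbf x,0)$ has Gaussian density at least one there. So the number of these components is constant for small $r$. Their germs are the *branches* at $\mathbf x$. By (2.2) only finitely many components over $\mathcal P_r$ meet $\mathcal P_{r/2}$, so near $(\mathbf x,0)$ the track is the union of its branches. The density $\Theta_{\mathcal U}(\mathbf x)$ of a piece at $(\mathbf x,0)$ is upper semicontinuous, and it is the sum of the densities of its branches.

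**Definition 2.4.** A pair $(\mathcal U,K)$ is a *uniform set* if $K\subset M$ is compact, $\Theta_{\mathcal U}$ is a constant $q$ on $K$, and the piece $\mathcal U$ has exactly one branch at each point of $K$.

**Lemma 2.5.** *Let $(\mathcal U,K)$ be uniform, $\mathbf x_i\in K$ and $r_i\to0$. Rescale about $(\mathbf x_i,0)$ by $r_i^{-1}$. Along a subsequence the sets $K$ converge to a closed set $K_\infty$, and there is a sum $W$ of $q$ Lagrangian planes through the origin with the following properties.*

(i) *The slices at any bounded sequence of times, and the cycles $[\mathcal U]$, converge to $W$ as oriented varifolds and locally in Hausdorff distance.*

(ii) *$W$ is invariant under translation by points of $K_\infty$.*

(iii) *For each $R$ and large $i$, exactly one component over $\mathcal P_{2R}$ meets $\mathcal P_R$.*

(iv) *The potential is real valued near the branch, and can be normalized so that $u-\frac12x\cdot y-t\theta\to0$ in $L^2_{\rm loc}$.*

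*Proof.* By Dini's theorem the Gaussian density ratios converge to $q$ uniformly on $K$. Hence $H+\mathbf x^\perp/2\tau\to0$ in $L^2_{\rm loc}(t<0)$, and the limit Brakke flow is self-similar. Huisken's formula weighted by $\theta^2$ bounds the Gaussian integral of $|H|^2$ over all $t<0$. By scale invariance the limit has $H=0$, and so $\mathbf x^\perp=0$. Thus $H$ and $\mathbf x^\perp$ both tend to zero in $L^2_{\rm loc}(t<0)$.

By [N1, Proposition 5.1], Lagrangians with bounded area and angle and with $\int|H|^2\to0$ subconverge to a sum of special Lagrangian integral currents. Here these are cones in $\mathbb C^2$, hence sums of planes. Since $\iint|H|\to0$ locally up to $t=0$, all slices converge to $W$ as currents. Their masses converge too, by Brakke's inequality and because $\cos\theta>0$ prevents cancellation. With Lemma 2.2 this gives (i). Points of $K_\infty$ have density $q$ in $W$, which gives (ii).

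Let $\psi_i\ge0$ be bounded functions with $\nabla\psi_i\to0$ in $L^2$ and $(\partial_t-\Delta)\psi_i\to0$ in $L^1$. Differentiating in $t$, and using the first variation along radial vector fields, we see that any limit of $\psi_i\,d\mu$ is independent of time and invariant under dilations. So it vanishes if its density at the origin is zero. For (iii) apply this to the indicator function of the components that do not contain the branch. The component containing the branch already accounts for density $q$.

By (iii) and Lemma 2.3(i), with $v=(F,t,u)$ and $z=\theta$, the potential oscillates by at most $C\rho^2$ over $\mathcal P_\rho$ at all small scales. So it has a real lift that tends to zero at the branch. The function $\mathcal B=u-\frac12x\cdot y-t\theta$ satisfies $(\partial_t-\Delta)\mathcal B=o(1)$ and $\nabla\mathcal B\to0$ in $L^2$, and $|\mathcal B|\le C\rho^2$ over $\mathcal P_\rho$. Taking $\psi_i=\mathcal B^2$ gives (iv). ∎

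In particular all densities are integers.

## 3 The flow near a smooth solution

### 3.1 The relative potential

We use Darboux charts that are almost unitary, in which $\{y=0\}$ is close to an almost calibrated plane. The graph of $DS(x,t)$ moves by mean curvature flow when
$$S_t=\mathcal F(x,DS,D^2S),$$
where $\mathcal F$ is its Lagrangian angle. By a *solution* we mean a smooth solution of this equation with small Hessian. The equation is then a small perturbation of the heat equation. So solutions and their differences satisfy interior estimates of all orders, and on a smaller cylinder an approximate solution can be corrected to an exact one.

For $X=(x_0,t_0)$ let $Q_r(X)=\{|x-x_0|<r,\ |t-t_0|<r^2,\ t\le0\}$, and write $Q_r=Q_r(0)$. Consider a piece that projects properly to such a cylinder, with degree $q>0$. Given a function $S$ with small Hessian, put
$$w=u-S,\qquad p=y-DS,\qquad\vartheta=\theta-S_t,\qquad f=S_t-\mathcal F(x,DS,D^2S).$$
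Let $a^{ij}\partial_i\partial_j+b\cdot D$ be the linearization of $\mathcal F$ at $S$. Write $dx=dx_1\wedge dx_2$, and $\iota_i$ for contraction with $\partial/\partial x_i$.

**Lemma 3.1.** *With constants depending on finitely many derivatives of $S$,*
$$dw=p\cdot dx+\vartheta\,dt,\qquad|\vartheta|\le C(|p|+|\nabla p|+|f|),\tag{3.1}$$
$$|(\partial_t-\Delta)w|+|(\partial_t-\Delta)p|\le C(|p|+|\nabla p|+|f|+|Df|).\tag{3.2}$$
*If $f=0$, then $(\partial_t-\Delta)\vartheta$ obeys the same bound. On each slice,*
$$|dx|=dx+O(|\nabla p|^2)\,d\mu,\qquad d\mu\le C|dx|+C|\nabla p|^2d\mu,\tag{3.3}$$
$$\vartheta\,dx=a^{ij}dp_j\wedge\iota_idx+b\cdot p\,dx+O(|p|^2+|\nabla p|^2+|f|)\,d\mu.\tag{3.4}$$

*Proof.* The identity in (3.1) is (2.1). The quantity $|\nabla p|$ measures the angle between the tangent plane and $\ker dp$. Where it is small, the slice is locally a graph. This graph is positively oriented, since the other orientation changes $\theta$ by $\pi$. There the remaining parts of (3.1), (3.3) and (3.4) follow by expanding $\theta=\mathcal F$. Elsewhere they are trivial.

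For an ambient function $\phi$, the expression $(\partial_t-\Delta)\phi$ is a smooth function of the point and the tangent plane. On the graph of $DS$ it is $O(|Df|)$ for $\phi=p$, and it is zero for $\phi=S_t$ if $f=0$. Finally $(\partial_t-\Delta)w=\vartheta-\nabla p\cdot\nabla x+p\cdot(\partial_t-\Delta)x$. ∎

**Lemma 3.2.** *If $S$ is a solution on $Q_2$ and $|p|\le\varepsilon$ there, with $\varepsilon$ small, then*
$$\sup_{Q_1}|\vartheta|+\|\nabla p\|_{L^2(Q_1)}\le C\varepsilon,\qquad\sup_{Q_1}(|w|+|p|)\le C\big(\|w\|_{L^2(Q_2)}+\varepsilon^2\big).$$

*Proof.* We have $(\partial_t-\Delta)|p|^2\le C|p|^2-|\nabla p|^2$. So $\iint\phi^4|\nabla p|^2\le C\iint\phi^2|p|^2$ for a cutoff $\phi$. The functions $\vartheta^2+C|p|^2$ and $w^2+|p|^2$ are subsolutions up to a multiple of themselves. The first estimate now follows from (2.2) and (3.1). Next,
$$(\partial_t-\Delta)w^2\le-c|p|^2+C|w|(|p|+|\nabla p|)+C\varepsilon^2|\nabla p|^2.$$
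Multiply by $\phi^2$, integrate, and absorb using the previous inequality. This gives $\iint\phi^2|p|^2\le C\iint w^2+C\varepsilon^4$, and (2.2) gives the second estimate. ∎

The *mean* of a function $\zeta$ on the piece is the function $\bar\zeta$ such that $q\bar\zeta\,dx$ is the pushforward of $\zeta\,dx$ to the base.

**Lemma 3.3.** *If in addition $|w|\le\varepsilon$ on $Q_2$, then there is a solution $h$ on $Q_1$ with $\|h-S\|_{C^k}\le C_k\varepsilon$, such that the mean of $u-h$ has $L^1$ norm at most $C\varepsilon^2$.*

*Proof.* By Stokes' theorem $\partial_t\bar w=\bar\vartheta$ and $D\bar w=\bar p$, while $q\,\partial_i\partial_j\bar w$ is the pushforward of $dp_j\wedge\iota_idx$. By (3.4), $\bar w$ solves the linearized equation up to a measure of mass $O(\varepsilon^2)$. So $\bar w$ is within $O(\varepsilon^2)$ in $L^1$ of a smooth solution $w_0=O(\varepsilon)$ of that equation. Correct $S+w_0$ by $O(\varepsilon^2)$ to an exact solution. ∎

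We call such an $h$ *balanced*. Two balanced solutions differ by $O(\varepsilon^2)$, with all derivatives, in the interior of their common domain.

### 3.2 Integral identities

For compactly supported $\Phi(x,t,w)$, Stokes' theorem gives
$$\frac d{dt}\int\Phi\,dx=\int(\Phi_t+\Phi_w\vartheta)\,dx.\tag{3.5}$$
Put $s=-\log\tau$, $\xi=x/\sqrt\tau$ and $G=e^{-|\xi|^2/4}$. Let $\langle\zeta\rangle=\int\zeta G\,d\xi$ be the signed integral over a slice. For $v=\phi(x,t)w$, with $\phi$ compactly supported in $x$, write $dv=P\cdot d\xi+\dot v\,ds$. For a symmetric matrix $a(x,t)$ define on each slice the $2$-form
$$A=-G^{-1}d\big(Ga^{ij}P_j\,\iota_id\xi\big).$$
With a dot denoting $\partial_s$ at fixed $\xi$, we have the exact identities
$$\frac d{ds}\langle v^2\rangle=2\langle v\dot v\rangle,\qquad\langle a(P,P)\rangle=\int vGA,\qquad\frac d{ds}\langle a(P,P)\rangle=\langle\dot a(P,P)\rangle+2\int\dot v\,GA.\tag{3.6}$$
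All three follow from Stokes' theorem. The third also uses $dP_i\wedge d\xi=ds\wedge d\dot v\wedge\iota_id\xi$, which comes from $d(dv)=0$.

### 3.3 Regular branches

**Definition 3.4.** The *excess* $e(\mathbf x,r)$ of $\mathcal U$ is the infimum of $1$ and of all $\varepsilon$ with the following property. The slices of $\mathcal U$ over $\mathcal P_r(\mathbf x)$ lie within $\varepsilon r$ of those of a Lagrangian mean curvature flow that is smooth and properly embedded in $\mathcal P_{2r}(\mathbf x)$ up to time $0$, with curvature at most $1/r$ and area ratios at most $3/2$. A branch at $\mathbf x$ is *regular* if $e(\mathbf x,r)=O(r^N)$ for every $N$, and *singular* otherwise. Let $Y\subset M$ be the set of points that carry a singular branch.

In the situation of Lemma 2.5, $e(\mathbf x_i,r_i)\to0$ exactly when $W$ is a multiple of a plane. The comparison flows are then graphs of solutions in a chart tangent to this plane. By Lemmas 2.5(iii), 3.2 and 2.3(i), after adding a constant to the solution, $|w|$ is bounded by a multiple of the excess on a smaller rescaled cylinder.

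## 4 Unique continuation

**Proposition 4.1.** *Suppose that a piece $\mathcal U$ projects properly to a cylinder about the origin, and that for small $r$ there are solutions $h_r$ on $Q_r$ with*
$$\sup_{Q_r}\big(|u-h_r|+|y-Dh_r|\big)=O(r^N)\quad\text{for every }N.\tag{4.1}$$
*Then there is a smooth function $S_0(x)$ near the origin such that $u-S_0$ and $y-DS_0$ tend to zero uniformly as $t\to0$. The cycle $[\mathcal U]$ is $q$ times the graph of $DS_0$, and (4.1) holds at every nearby point $(x,0)$.*

A regular branch satisfies (4.1). Indeed, its comparison flows at consecutive scales differ by $O(r^N)$, so a single chart serves at all scales. We choose the chart tangent to the limit plane.

### 4.1 A centre function

Call $Q_r(X)$ *good* if it carries a solution $h$ with $|u-h|+r|y-Dh|\le r^{20}$. Fix small constants $r_0,c_0>0$, and for $X\in Q_{r_0}$ put
$$\ell_0(X)=\inf\{\rho>0:Q_r(X)\text{ is good for all }r\in[\rho,r_0]\},$$
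$$\ell(X)=\sup_{X'}\big(\ell_0(X')-c_0|X-X'|\big).$$
Here $|\cdot|$ is the Euclidean norm in $(x,t)$. The function $\ell\ge\ell_0$ is $c_0$-Lipschitz, and (4.1) gives $\ell(X)=O(|X|^N)$ for every $N$.

**Lemma 4.2.** *Near the origin there is a function $S\in C^8$ such that*
$$|w|\le C\ell^{20},\quad|p|\le C\ell^{19},\quad|\vartheta|\le C\ell^{18},\quad|f|+|Df|\le C\ell^{35},\tag{4.2}$$
*and $\iint_{Q_{8\ell(X)}(X)}|\nabla p|^2\le C\ell(X)^{40}$. Moreover, for each $X$ with $\ell(X)>0$ there is $X'$ such that, with $\ell'=\ell(X')$,*
$$\ell(X)\le2\ell',\qquad|X-X'|\le C\ell',\qquad\iint_{Q_{8\ell'}(X')}w^2\,|dx|\,dt\ge c\,\ell'^{\,44}.\tag{4.3}$$
*If $\ell\le\delta$ on the ball of radius $C\delta$ about $X$, then $X'$ lies in that ball.*

*Proof.* Solutions on good cylinders of consecutive dyadic radii differ by $O(r^{20-j})$ in derivatives of parabolic order $j$. So their derivatives of parabolic order less than $20$ are uniformly bounded. By Lemma 3.3 there is a balanced solution $h_X$ on $Q_{16\ell(X)}(X)$. Neighbouring ones differ by $O(\ell^{38-j})$ in derivatives of order $j$. Glue them with a partition of unity for a Vitali cover by the cylinders $Q_{\ell(X)}(X)$. To cross the set $\{\ell=0\}$, do this with $\max(\ell,\lambda)$ in place of $\ell$, and take a subsequential limit as $\lambda\to0$. Lemma 3.2 gives the upper bounds.

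Choose $X'$ with $\ell_0(X')-c_0|X-X'|\ge\ell(X)/2$. The first two inequalities in (4.3) hold, and also $\ell'\le2\ell_0(X')$. Suppose the $d\mu\,dt$-integral of $w^2$ over $Q_{8\ell'}(X')$ were a small multiple of $\ell'^{\,44}$. Then Lemma 3.2, applied to $h_{X'}$, would make $Q_r(X')$ good for $\ell'/4\le r\le2\ell'$. This contradicts $\ell'\le2\ell_0(X')$. By (3.3) we may replace $d\mu$ by $|dx|$. Finally, on the segment from $X$ to $X'$ the function $\ell$ is at least $c_0$ times the distance from $X$. ∎

For each $t$ we now take for $x$ the geodesic normal coordinates at the origin of the metric inverse to $a^{ij}$. Under this change $w$ is unchanged, $p$ and $\vartheta$ transform as components of $dw$, and all the estimates above persist. We gain
$$a^{ij}x_j=x_i,\qquad|\dot a|\le C|x|^2=C\tau|\xi|^2.\tag{4.4}$$

### 4.2 A Carleman estimate

Let $\Sigma(\alpha,r)=\{|x|\le r,\ 0\le\tau\le2r^2/\alpha\}$.

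**Lemma 4.3.** *There are $N$, $C$ and $r_1>0$ with the following property. Suppose that $\alpha^{-1/8}\le r\le r_1$ and $\delta:=\sup_{\Sigma(\alpha,r)}\ell\le\alpha^{-N}$. Put $d=\alpha^{-1/4}$. Then*
$$\ell\le C\big(\delta^{7/4}+\exp(-\alpha^{1/8}/40)\big)\quad\text{on }\Sigma(32\alpha,r-3d).$$

*Proof. Step 1: the weight.* For a large constant $\Lambda$, and for $z=\alpha\tau\le1/2\Lambda$, put
$$\beta=\alpha(-\log z+\Lambda z),\qquad\psi=-\log z+\Lambda z-\frac{|x|^2}{8z},\qquad\mathcal W=e^{2\beta}G=e^{2\alpha\psi}.$$
Then $|\dot\beta|\le\alpha$ and $\ddot\beta=\Lambda\alpha^2\tau$. On $\{|x|=r\}$ the function $\psi$ attains its maximum $\psi_r$ at some $z_r\in[r^2/8,r^2/4]$. Put $\tilde\psi=\psi-\psi_r$.

The set $\{\tilde\psi\ge d/2\}$ lies in $\Sigma(\alpha,r)$, at distance at least $\alpha^{-2}$ from its side and bottom. On it $|X|\le(\alpha\tau)^{1/3}$. For small $r_1$ we have $\ell\le|X|^{3N}$ as well as $\ell\le\alpha^{-N}$, and therefore
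$$\ell\le(\tau/\alpha)^{N/3}\quad\text{on }\{\tilde\psi\ge d/2\}.\tag{4.5}$$
For large $N$, the weight $\mathcal W$ thus varies by a bounded factor on the cylinders and balls of Lemma 4.2. A Vitali covering by these balls gives
$$\iint_{\tilde\psi\ge3d}\mathcal W\ell^{41}\,dx\,dt\le C\iint_{\tilde\psi\ge2d}\mathcal W\,w^2\,|dx|\,dt.\tag{4.6}$$

*Step 2: the inequality.* Let $\chi$ be a cutoff function of $\tilde\psi/d$ that vanishes for $\tilde\psi\le d$ and equals one for $\tilde\psi\ge2d$. Put $v=e^\beta\chi w$. By (3.4) and (4.4),
$$A=\zeta\,d\xi+E,\qquad\zeta=\dot\beta v-\dot v+R.$$
Here $|R|\le C\sqrt\tau|P|+R_\chi$, where $R_\chi\le(\alpha/\tau)^Ce^\beta(|w|+|p|)$ is supported in $\{d\le\tilde\psi\le2d\}$. The error satisfies $|E|\le Ce^\beta\chi(|\nabla p|^2+|f|)\,d\mu$.

Let $\|\cdot\|$ be the $L^2$ norm for the positive measure $G|d\xi|$. In the rest of this step we suppress the terms involving $E$, and the terms that arise when $d\xi$ is replaced by $|d\xi|$. By (3.3) and Lemma 4.2, after integration in $s$ they are all bounded by
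$$\mathcal E=\iint_{\tilde\psi\ge d/2}(\alpha/\tau)^C\,\mathcal W\ell^{53}\,dx\,dt,$$
with an exponent $C$ independent of $N$.

By (3.6),
$$\frac d{ds}\Big(\dot\beta\langle v^2\rangle-\langle a(P,P)\rangle\Big)=\ddot\beta\|v\|^2+2\|\dot v\|^2-2\langle\dot vR\rangle-\langle\dot a(P,P)\rangle.$$
Integrate in $s$. There are no boundary terms, since $\ell$ vanishes to infinite order at the origin. Using (4.4) we get
$$\int\big(\ddot\beta\|v\|^2+\|\dot v\|^2\big)ds\le C\int\big(\tau\|(1+|\xi|)P\|^2+\|R_\chi\|^2\big)ds.\tag{4.7}$$

Testing $A$ against $(1+|\xi|^2)v$ gives
$$c\|(1+|\xi|)P\|^2\le\|\zeta\|\,\|(1+|\xi|^2)v\|+2\|v\|\,\||\xi|P\|.$$
Stokes' theorem for $v^2|\xi|^2G\,\xi^i\iota_id\xi$ gives $\||\xi|^2v\|\le8\|v\|+4\||\xi|P\|$. Hence, as $\tau$ is small,
$$\|(1+|\xi|)P\|^2\le C(\|\zeta\|^2+\|v\|^2)\le C\big(\alpha^2\|v\|^2+\|\dot v\|^2+\|R_\chi\|^2\big).$$
For large $\Lambda$ this is absorbed in (4.7). Restoring the errors, we obtain
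$$\int\ddot\beta\|v\|^2ds\le C\int\|R_\chi\|^2ds+C\mathcal E.$$

The left side controls (4.6). By (4.5), the part of $\mathcal E$ where $\tilde\psi\ge3d$ is absorbed by the left side of (4.6). All other terms are at most $Ce^{2\alpha(\psi_r+3d)}$. Since $\ell$ is Lipschitz, it follows that $\ell^{44}\le Ce^{-2\alpha d}$ wherever $\tilde\psi\ge5d$. This region contains the disc $\{|x|\le r-d\}$ at $\tau=\tau_1:=z_r/\alpha$.

*Step 3: forward in time.* By (3.2) and (4.2), the function $\Psi=w^2+|p|^2$ satisfies $(\partial_t-\Delta)\Psi\le C\Psi+C\delta^{70}$. On the disc just found, $\Psi\le Ce^{-\sqrt\alpha}$. Apply the maximum principle over $\{|x|\le r-d,\ \tau\le\tau_1\}$, using on the side the supersolution
$$\exp\big(\sqrt\alpha\,(|x|^2-(r-d)^2)+C\alpha(t+\tau_1)\big).$$
This gives $\Psi\le C(\delta^{70}+\exp(-\alpha^{1/8}))$ for $|x|\le r-2d$ and $\tau\le\tau_1$. By (4.3), $\ell^{40}$ obeys the same bound on $\Sigma(32\alpha,r-3d)$. ∎

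### 4.3 Proof of Proposition 4.1

Start with $r=r_1$ and $\alpha=r_1^{-9}$. For small $r_1$ the hypothesis of Lemma 4.3 holds, because $\ell$ vanishes to infinite order. The conclusion of the lemma implies its hypothesis at the next step, and the total loss in radius is less than $r_1/2$. Iterating gives $\ell=O(\tau^{N'})$ for every $N'$ on $\{|x|\le r_1/2\}$.

So $w$ and $p$ tend to zero as $t\to0$, and the constancy theorem identifies $[\mathcal U]$, with $S_0=S(\cdot,0)$. The error $f$ vanishes to infinite order at $t=0$. Correcting $S$ to an exact solution on $Q_r(x,0)$ therefore gives (4.1) at $(x,0)$. Comparing these solutions at consecutive scales shows that $S_0$ is smooth. ∎

**Corollary 4.4.** *The set $Y$ is closed, and outside it $L_T$ is locally a finite sum of smooth discs with multiplicities. Moreover $Y$ is a countable union of uniform sets whose branches are singular.*

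*Proof.* The first statement follows from Proposition 4.1. Consider the countably many components $\mathcal U$ over $\mathcal P_r(\mathbf x)$, with $r$ rational and $\mathbf x$ in a countable dense set, and the integers $q$ with $\Theta_{\mathcal U}\le q$ on $\bar B_{r/2}(\mathbf x)$. The points of this ball at which $\mathcal U$ has a singular branch of density $q$ form a uniform set. This set is compact, by upper semicontinuity of density and openness of regularity. Every singular branch belongs to one of these sets. ∎

## 5 Blow-ups

### 5.1 Frequency

Let $(\mathcal U,K)$ be uniform. Let $\mathbf x_i\in K$, $r_i\to0$ and $\varepsilon_i\to0$, and suppose that for some $\kappa\ge0$,
$$\limsup_i\,e(\mathbf x_i,Rr_i)/\varepsilon_i\le CR^\kappa\quad\text{for all }R\ge1.\tag{5.1}$$
Rescale by $r_i^{-1}$. On each $Q_R$ there are balanced solutions relative to which $R^{-2}|w|+R^{-1}|p|+|\vartheta|\le C\varepsilon_iR^\kappa$. Any two of them differ by $o(\varepsilon_i)$.

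A *blow-up* along $K$ is a subsequential limit of the pushforwards of $d\mu\,dt$ under $(x,t,w/\varepsilon_i,p/\varepsilon_i,\vartheta/\varepsilon_i)$. We use the letters $w,p,\vartheta$ also for the coordinates of the limit. The limit projects to $q$ times Lebesgue measure, and $w$ has mean zero. By (3.5), the distribution of $(x,w)$ on a slice converges for each $t\le0$ and is continuous in $t$. Lemma 2.3 applies with $v=(F,t,w/\varepsilon_i)$ and $z=(p,\vartheta)/\varepsilon_i$. The blow-up is *zero* if $w=0$ almost everywhere.

For $x_0\in\mathbb R^2$ let $I(x_0,\tau)$ be the integral of $w^2$ at time $-\tau$ against the backward heat kernel centred at $(x_0,0)$. Put $N(x_0,\tau)=\tau\partial_\tau I/I$.

**Lemma 5.1.** (i) *If $\mathbf x_i'\in K$ converge after rescaling to $x_0$, then*
$$\limsup_i\,e(\mathbf x_i',\rho r_i)/\varepsilon_i\le C\rho^{-2}I(x_0,C\rho^2)^{1/2}.$$

*Suppose now that the blow-up is not zero.*

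(ii) *$N(x_0,\tau)$ is nondecreasing in $\tau$ and is at most $\kappa+2$. It is a constant $k$ exactly when the blow-up is homogeneous about $x_0$, that is, $2t\vartheta+(x-x_0)\cdot p=kw$.*

(iii) *$w$ does not vanish identically at $t=0$.*

(iv) *The function $N(x_0)=N(x_0,0+)$ is upper semicontinuous, and $N\ge1$ on $K_\infty$. At $x_0\in K_\infty$, the normalized rescalings of the blow-up subconverge to a nonzero blow-up along $K$ that is homogeneous of degree $N(x_0)$. We call it a tangent.*

*Proof.* By (3.4), $\sum_jdp_j\wedge\iota_jdx=\vartheta\,dx+o(\varepsilon_i)$ in $L^1$ of spacetime. So (3.6) passes to the limit with $a$ the identity and $A=-\dot w\,d\xi$. Polynomial growth allows us to remove the cutoff. We obtain
$$\frac d{ds}\langle w^2\rangle=2\langle w\dot w\rangle=-2\langle|P|^2\rangle,\qquad\frac d{ds}\langle|P|^2\rangle=-2\langle\dot w^2\rangle.$$
By Cauchy–Schwarz, $\log I$ is convex in $s$, and it is affine only if $\dot w$ is a constant multiple of $w$. Together with the growth bound this gives (ii). The same convexity for a kernel centred at $(0,1)$ gives (iii).

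By (3.5) and Stokes' theorem, the integral of $|w|$ against any backward heat kernel decreases in time. Cauchy–Schwarz then bounds the average of $|w|$ on $Q_\rho(x_0,0)$ by $CI(x_0,4\rho^2)^{1/2}$. Lemma 3.2 bounds suprema by $L^2$ averages on all cylinders, and hence, by the usual interpolation, by $L^1$ averages. This proves (i).

By (i) and (ii), a diagonal sequence satisfies (5.1) at the new scales. So tangents are blow-ups, and they have constant frequency. Finally let $x_0\in K_\infty$. By Lemmas 2.5(iii) and 2.3(i), $w$ oscillates by at most $C\rho$ over $Q_\rho(x_0,0)$. It has mean zero, so $|w|\le C\rho$ there, and $N(x_0)\ge1$. ∎

**Lemma 5.2.** (i) *A singular branch all of whose tangent flows are multiple planes has a nonzero blow-up.*

(ii) $\mathcal H^2(Y)=0$.

*Proof.* (i) Choose $\kappa$ with $e(\mathbf x,r)\ne O(r^\kappa)$. Choose $r_i\to0$ such that $r_i^{-\kappa}e(\mathbf x,r_i)$ is at least half the supremum of this quantity over larger radii. Then (5.1) holds with $\varepsilon_i=e(\mathbf x,r_i)$, and the blow-up is nonzero by Lemma 5.1(i).

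(ii) Let $(\mathcal U,K)$ be as in Corollary 4.4, and suppose that $[\mathcal U]$ gives $K$ positive mass. At a density point of $K$ we have $K_\infty\supset\operatorname{spt}W$ for every sequence of scales, so every $W$ is a multiple plane. The blow-up from (i) then has $N\ge1$ at every point, so $w=0$ at $t=0$. This contradicts Lemma 5.1(iii). Thus $K$ has zero mass, and $\mathcal H^2(K)=0$ by Lemma 2.2. ∎

### 5.2 Models

Let $\Pi_k(x_1,t)=x_1^k+\cdots$ be the homogeneous solution of the heat equation that is a polynomial of parabolic degree $k$. For $k\geq2$, its only common zero with $\partial_1\Pi_k$ in $\{t\le0\}$ is $(0,0)$.

**Lemma 5.3.** *Suppose that a nonzero blow-up is homogeneous of the same degree $k$ about $0$ and about another point of $K_\infty$. Then $k\ge2$ is an integer, and after a rotation the blow-up is a weighted sum of finitely many sheets*
$$(w,p,\vartheta)=c_j(\Pi_k,D\Pi_k,\partial_t\Pi_k),\qquad c_1<\dots<c_m,\quad m\ge2.$$
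*Moreover $K_\infty\subset\{x_1=0\}$, and $(w,p,\vartheta)/\varepsilon_i$ converges to the union of the sheets uniformly on compact subsets of $\{t\le0,\ (x_1,t)\ne(0,0)\}$.*

We call such a blow-up a *model* of degree $k$.

*Proof.* Put the second point on the $x_2$-axis. Subtracting the two homogeneity relations gives $p_2=0$. So $p_2/\varepsilon_i\to0$ locally uniformly, by Lemma 2.3(ii). Write $\tilde w=w/\varepsilon_i$ and $\tilde p=p/\varepsilon_i$, and let $\phi(x,t,\tilde w,\tilde p_1)$ have compact support.

Stokes' theorem for $\tilde p_2\phi\,\iota_jdx$ shows that $\iint\phi\,d\tilde p_2\wedge\iota_jdx\to0$. Since the slices are Lagrangian, $dp_1\wedge\iota_2dx=dp_2\wedge\iota_1dx$. Stokes' theorem for $\phi\,\iota_jdx$, together with (3.4), now shows that the blow-up is invariant under the vector fields
$$\partial_{x_2}\qquad\text{and}\qquad\partial_{x_1}+p_1\partial_w+\frac{kw-x_1p_1}{2t}\,\partial_{p_1}.$$
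Its support therefore consists of entire solutions of Hermite's equation $2tw''+x_1w'=kw$ with polynomial growth. So $k$ is an integer and $w=c\,\Pi_k$.

By (3.5) the distribution of $c$ does not depend on $t$. By Lemma 2.3(i) each point of its support is an atom of definite mass, so there are finitely many. There are at least two, because $w$ has mean zero. The inclusion of $K_\infty$ follows from $N\ge1$.

Lemma 2.3(ii) gives uniform convergence where $\Pi_k\ne0$. At a simple zero of $\Pi_k$ it shows that limit points have the stated form for some real $c$. We must exclude $c\notin\{c_j\}$. Write $dp_1\wedge dp_2=\mathsf j\,d\mu$ on the slices. We claim that
$$|\nabla p|^2\le C(\varepsilon_i^2-\mathsf j).$$
Where $|\nabla p|$ is small, $\mathsf j$ is a positive multiple of the determinant of a symmetric matrix whose $a$-trace is $O(\varepsilon_i+|\nabla p|^2)$, by (3.4). Elsewhere, since $\vartheta\to0$, the tangent plane is close to a special Lagrangian plane with the phase of $\{y=0\}$, and on such planes $-\mathsf j=|\nabla p|^2/2$. This proves the claim.

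Thus the closed form $\varpi=C\operatorname{Re}\Omega-d\tilde p_1\wedge d\tilde p_2$ is at least $c(1+|\nabla\tilde p|^2)\,d\mu$. Integrating by parts against the square of a cutoff shows that $\int|\nabla\tilde p|^2$ is locally bounded on every slice.

Suppose there is a limit point with $c\notin\{c_j\}$, and let $\phi(x,\tilde p)$ be a bump function at it, supported away from the sheets. Lemma 2.2 for the immersion $(F,\tilde p)$ gives $\int\phi\,\varpi\ge c>0$ on the corresponding slices. But on these slices $\phi$ is supported over a shrinking neighbourhood of the zero lines of $\Pi_k$, so $\int\phi\operatorname{Re}\Omega\to0$. Also
$$\Big|\int\phi\,d\tilde p_1\wedge d\tilde p_2\Big|=\Big|\int\tilde p_2\,d\phi\wedge d\tilde p_1\Big|\to0.$$
This is a contradiction.

Finally, if $k=1$, then $\tilde p_1$ converges to $\{c_j\}$ uniformly on all compact sets, which contradicts Lemma 2.5(iii). ∎

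**Lemma 5.4.** *Suppose that $K$ is a continuum with more than one point. In a nonzero blow-up along $K$, the points that have a model as a tangent are dense in $K_\infty$. Hence, if every model along $K$ has degree at least $k$, a nonzero blow-up with $\kappa+2=k$ is a model of degree $k$.*

*Proof.* Every point of $K_\infty$ lies in arbitrarily small nontrivial continua in $K_\infty$. On such a continuum the upper semicontinuous function $N$ has a point of continuity $x_0$. A tangent at $x_0$ has a second point of frequency $N(x_0)$, so it is a model. For the last statement, upper semicontinuity gives $N\ge k$ on $K_\infty$. By Lemma 5.1(ii) the blow-up is then homogeneous about every point of $K_\infty$. ∎

## 6 The singular set contains no continuum

**Proposition 6.1.** *$Y$ is totally disconnected.*

By Corollary 4.4 and the countable sum theorem for zero-dimensional closed sets [HW], it suffices to exclude a uniform set $(\mathcal U,K)$ with singular branches in which $K$ is a nontrivial continuum. We assume throughout this section that one exists. By Lemma 2.5(ii), every limit cone along $K$ consists of planes through a common line. Distinct Lagrangian planes through a common line have distinct angles.

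### 6.1 Two cases

Let $\operatorname{osc}(\mathbf x,r)$ be the oscillation of $\theta$ on $\mathcal U$ over $\mathcal P_r(\mathbf x)$. Fix a small $r_2>0$.

**Lemma 6.2.** *For $0<\gamma<1$, $\mathbf x\in K$ and $r\le r_2$,*
$$e(\mathbf x,r)\le C_\gamma\Big(r^\gamma+\sup_{r\le\sigma\le r_2}(r/\sigma)^\gamma\operatorname{osc}(\mathbf x,\sigma)\Big).$$

*Proof.* Suppose that the ratio of the left side to the bracket tends to infinity along $(\mathbf x_i,r_i)$. It still does so if we replace $r_i$ by a radius that almost maximizes $\sigma^{-\gamma}e(\mathbf x_i,\sigma)$ over $\sigma\ge r_i$. The bracket tends to zero, so the limit cone is a multiple plane and $\varepsilon_i=e(\mathbf x_i,r_i)\to0$.

We get a nonzero blow-up along which $\theta$ is constant up to $o(\varepsilon_i)$. If $h$ is the balanced solution, then $h_t$ solves the linearized equation. So in the limit $\vartheta$ is a smooth function of $(x,t)$. It has mean zero, so it vanishes. But no model has $\vartheta=0$, which contradicts Lemma 5.4. ∎

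**Case A: $\operatorname{osc}$ has no uniform power decay on $K$.** We can then choose $\gamma_i\to0$, $\mathbf x_i\in K$ and $r_i\to0$ such that $\varepsilon_i=\operatorname{osc}(\mathbf x_i,r_i)\ge r_i^{\gamma_i}$ and
$$\operatorname{osc}(\mathbf x_i,Rr_i)\le2R^{\gamma_i}\varepsilon_i\quad\text{for }1\le R\le r_2/r_i.$$
Rescale by $r_i^{-1}$, and put $\tilde\theta=(\theta-\theta_i)/\varepsilon_i$, where $\theta_i$ is a value of $\theta$ over $\mathcal P_1$.

**Lemma 6.3.** *In Case A, rescale further by factors $\sigma_i^{-1}\ge1$ about a bounded sequence of points of $K$. Along a subsequence, one of the following holds.*

(i) *$\tilde\theta$ tends locally uniformly to a constant.*

(ii) *$K_\infty$ lies in a line $\mathfrak l$, and $\tilde\theta$ converges to a finite set of at least two values, uniformly on compact sets that avoid $\mathfrak l\times\{0\}$. Each value is taken on an entire sheet of the limit.*

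*Proof.* Suppose first that $\varepsilon_i\not\to0$. By Lemma 2.5(iv), the plane of $W$ with angle $\theta^j$ carries the potential $\frac12x\cdot y+t\theta^j$. If there are at least two planes, their lifts to $(\mathbf x,t,u)$-space are disjoint away from $\mathfrak l\times\{0\}$. Lemma 2.3(ii) gives the claim.

Suppose that $\varepsilon_i\to0$. Lemma 6.2 with $\gamma=1/4$ gives (5.1) with $\kappa=0$. By Lemma 5.4 the blow-up is zero or a model of degree two, so $\vartheta=0$ or $\vartheta=2c_j$. The functions $(h_t-\theta_i)/\varepsilon_i$ converge to a bounded ancient solution of the heat equation, which is constant. ∎

For $\sigma_i=1$ alternative (ii) holds. Let $a<b$ be two consecutive limit values.

**Case B: $\operatorname{osc}(\mathbf x,r)\le Cr^\gamma$ on $K$ for some $\gamma\in(0,1)$.** Then $e(\mathbf x,r)\le Cr^\gamma$ on $K$. Models exist, by Lemmas 5.2(i) and 5.4. Choose one of least degree $k$ and, among those, with the largest number $m$ of sheets. Let $\mathbf x_i,r_i,\varepsilon_i,c_j$ be its data, and let $\mathfrak l=\{x_1=0\}$. We keep its Darboux charts, which we only translate from now on. Because $e$ decays, the comparison solutions at all smaller scales have small Hessian in these charts.

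### 6.2 Labels

In both cases we work in the flow rescaled by $r_i^{-1}$, and write $K_i$ for the rescaled $K$. Since $K$ is connected, arbitrarily long segments of $\mathfrak l$ are limits of subcontinua of $K_i$. We move the origin to a point of $K_i$ near the middle of such a segment of length $200$.

Fix a small $\eta$ and a large $\Lambda$. For $\mathbf x\in K_i\cap B_4$ and $\sigma\le1$, call $(\mathbf x,\sigma)$ *good* if there is a line $\mathfrak l'$ through $\mathbf x$ for which (G) holds, together with (A) in Case A or (B) in Case B. Here $E$ denotes the part of $\mathcal P_\sigma(\mathbf x)$ where $\operatorname{dist}(\cdot,\mathfrak l')+\sqrt\tau\ge\sigma/8$.

- **(G)** $K_i\cap B_{4\sigma}(\mathbf x)$ lies within $\eta\sigma$ of $\mathfrak l'$. It contains a continuum that comes within $2\eta\sigma$ of both ends of $\mathfrak l'\cap B_{4\sigma}(\mathbf x)$.
- **(A)** $\tilde\theta\ne(a+b)/2$ over $E$.
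- **(B)** $\mathfrak l'$ is parallel to $\mathfrak l$, and $e(\mathbf x,8\sigma)\le\Lambda\varepsilon_i\sigma^{k-2}$. At each point over $E$, the vector $(\sigma^{-k}w,\sigma^{1-k}p)/\varepsilon_i$ is within $\eta$ of $c_j(\Pi_k,D\Pi_k)$ for some $j$. Here $w,p$ are taken relative to a balanced solution on the cylinder of radius $\sigma$ at $\mathbf x$, and $\Pi_k$ is evaluated in the coordinates rescaled to that cylinder.

Let $\rho(\mathbf x)$ be the supremum of the bad $\sigma$, or zero if there are none. Convergence at scale one gives $\sup\rho\to0$ as $i\to\infty$.

Given a point of the track over $(\mathbf x',t)$, let $\mathbf x\in K_i$ be nearest to $\mathbf x'$, and put $\sigma=2(|\mathbf x'-\mathbf x|+\sqrt\tau)$. If $(\mathbf x,\sigma)$ is good, then (G) shows that the point lies over $E$. We give it a *label*: the sign of $\tilde\theta-(a+b)/2$ in Case A, and the index $j$ in Case B. In Case B, descriptions at comparable scales and nearby centres differ by $O(\eta)$, while $(\Pi_k,D\Pi_k)$ is bounded away from zero on $E$. So for small $\eta$ the label is well defined. In both cases it is locally constant.

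If $\rho=0$ on $K_i\cap B_2$, then labels are defined over all of $\mathcal P_{1/8}$, and at least two occur over $\mathcal P_{1/16}$. For large $i$ this contradicts Lemma 2.5(iii).

### 6.3 Proof of Proposition 6.1

We may therefore choose $\mathbf x_i'$ at which $\rho(\mathbf x)^{1/2}-(|\mathbf x|-2)_+$ is at least half its supremum, which is positive. Put $\rho_i=\rho(\mathbf x_i')$, and choose a bad pair $(\mathbf x_i',\sigma_i)$ with $\sigma_i\ge\rho_i/2$. We will show that this pair is good for large $i$.

By the choice of $\mathbf x_i'$ we have $\rho(\mathbf x)\le8\rho_i+2|\mathbf x-\mathbf x_i'|^2$. So for small $\tau_0$, labels are defined over
$$\mathcal R=\{400\rho_i^2\le\tau\le\tau_0,\ |\mathbf x-\mathbf x_i'|\le2\tau^{1/3}\},$$
and each label defines a piece there. Let $\chi$ be a cutoff function of $|\mathbf x-\mathbf x_i'|/\tau^{1/3}$, supported in this region. In Gaussian integrals centred at $(\mathbf x_i',0)$, terms containing derivatives of $\chi$ carry a factor $\exp(-c\tau^{-1/3})$. Their total contribution tends to zero with $\tau_0$. Below we first let $i\to\infty$ and then $\tau_0\to0$.

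*Case A.* Apply Huisken's formula with the cutoff $\chi^2$ to each of the two pieces. Their Gaussian masses decrease up to small errors, and the sum of these masses tends to $q$. So both stay bounded below.

The Gaussian integrals of $(\tilde\theta-a)_+^2$ on the lower piece, and of $(b-\tilde\theta)_+^2$ on the upper piece, also decrease up to small errors. They tend to zero at $\tau=\tau_0$, and hence also at $\tau=400\rho_i^2$. So the limit at scale $\sigma_i$ satisfies Lemma 6.3(ii), and none of its values lies in $(a,b)$. This gives (A).

*Case B.* The pairs $(\mathbf x_i',\sigma)$ with $\sigma>\rho_i$ are good. So (5.1) holds at scale $\sigma_i$, with normalization $\varepsilon_i\sigma_i^{k-2}$ and $\kappa=k-2$. By Lemma 5.4 the new blow-up is zero or a model of degree $k$.

Let $\mathsf d$ be the difference of the means of $u$ over the pieces with labels $j$ and $j'$. It does not depend on any choice of comparison solution. Since $e(\mathbf x_i',\sigma)\le C(r_i\sigma)^\gamma$, we can compare balanced solutions at consecutive scales. This shows that their linearized operators on $Q_\sigma$ differ by $o(1)\sigma^\gamma$, in scale invariant norms, from a single operator $a_i^{lm}\partial_l\partial_m$ with constant coefficients tending to the identity.

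Let $\phi$ be supported in $Q_\sigma$ and in the base of $\mathcal R$, with $|\phi|+\sigma|D\phi|+\sigma^2(|D^2\phi|+|\phi_t|)\le1$. Applying (3.4) and Lemma 3.2 to each of the two pieces gives
$$\Big|\iint\mathsf d\,(\phi_t+a_i^{lm}\partial_l\partial_m\phi)\Big|\le o(1)\,\varepsilon_i\,\sigma^{k+2+\gamma}.\tag{6.1}$$

Let $G_i$ be the backward heat kernel of this operator, and let $\nu$ be a multi-index of order $k$. Test with $\chi\,\partial^\nu G_i$, cut off in time near $\tau=\tau_0$ and near $\tau=400\rho_i^2$. Decompose this function dyadically in $\sigma=|x|+\sqrt\tau$. Each part has size $O(\sigma^{-2-k})$, so the errors (6.1) sum to $o(\varepsilon_i)$. Hence $\varepsilon_i^{-1}\int\mathsf d\,\chi\,\partial^\nu G_i\,dx$ has the same limit at both ends of the time interval.

Each label defines a piece, so its limit is a combination of sheets of the new blow-up with constant weights. We have shown that the limit of $\mathsf d$ in the new blow-up has the same $k$th spatial derivatives as $(c_j-c_{j'})\Pi_k$. So the new blow-up is a model with the same line $\mathfrak l$. Both blow-ups have mean zero, so the average coefficient of the sheets with label $j$ is $c_j$.

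By (B) at a large multiple of $\sigma_i$, every sheet with label $j$ has coefficient within $C\eta$ of $c_j$. So different labels use different sheets. There are at most $m$ sheets, so each label has exactly one, with coefficient $c_j$. The new model therefore equals the old one. Lemmas 5.3 and 5.1(i) give (B), if $\Lambda$ was chosen large in terms of this model.

In both cases the limit of $K_i$ at scale $\sigma_i$ lies in a line. The pair $(\mathbf x_i',4\sigma_i)$ is good, so the continuum it provides converges to a segment of that line extending beyond both ends of $B_4$. A subcontinuum of it gives (G). Thus $(\mathbf x_i',\sigma_i)$ is good, a contradiction. ∎

## 7 Counting the singular points

### 7.1 Setting up the count

Let distinct points $\mathbf x_i\in Y$ converge to $\mathbf x_0$, and choose a singular branch at each. Along a subsequence, these branches lie in a piece $\mathcal U$ that represents a single branch at $\mathbf x_0$, and on which $u$ is real valued. Use Darboux coordinates centred at $\mathbf x_0$, and put $\rho_i=|\mathbf x_i|$. We may assume that $\rho_{i+1}/\rho_i\to0$, that the rescalings by $\rho_i^{-1}$ converge to a cone $W$, and that $\mathbf x_i/\rho_i\to\mathbf e\in W$.

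There is a smooth map $\varphi=(\log|\mathbf x|,\varphi_2)$ from a conical neighbourhood of $W\setminus\{0\}$ to $\mathbb R\times S^1$ that preserves orientation on each plane of $W$. To construct it, take $\varphi_2=\operatorname{Re}\Omega(\mathbf v,\mathbf x)/|\mathbf x|$ near $\mathbf v=\mathbf e$ and near each point $\mathbf v$ where two circles of the link cross. Then extend it monotonically along the remaining arcs.

Fix a small disc $\Delta$ centred at $\varphi(\mathbf e)$, and a small ball $B$ centred at $\mathbf e$ with $\varphi(B)\subset\frac12\Delta$. At scale $\rho_i$, the *degree* of a sub-cycle in $\frac12B$ is the degree of $\varphi$ at $\varphi(\mathbf e)$.

By the constancy theorem, a sub-cycle of $W$ has constant multiplicity on each planar sector. Compactness and Lemma 2.2 give the following two facts. They hold for sub-cycles of $[\mathcal U]$, and of slices at times $\tau$ up to the square of the scale.

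- **(D)** For large $i$, a sub-cycle in $\frac12B$ that meets $\frac14\bar B$ has positive degree. The same holds for a sub-cycle over $\Delta$ that meets $\varphi^{-1}(\frac12\Delta)$, and for a sub-cycle in a shell that meets its middle sphere.
- **(P)** Let $\mathbf x$ lie in a uniform set, and let $\rho$ be small. A sub-cycle in $B_{4\rho}(\mathbf x)\setminus\bar B_{\rho/4}(\mathbf x)$ that meets the sphere of radius $\rho$ also meets the spheres of radii $\rho/2$ and $2\rho$.

**Proposition 7.1.** *For all but finitely many $i$ there are times $t_j\to0$ such that, at scale $\rho_i$, every component of the slice at $t_j$ over $B$ that meets $\frac14\bar B$ has degree one.*

*Proof.* Fix a large $i_0$ and any $i_1>i_0$, and let $t$ be close to $0$. For $i_0<i<i_1$, consider the components $\Sigma$ of the slice over the shell $\{|\log(|\mathbf x|/\rho_i)|\le1\}$ that meet $\varphi^{-1}(\frac12\Delta)$. Here and below, radii are perturbed to regular values. Each $\Sigma$ has degree $d>0$. So on each side it has a boundary curve along which $\varphi_2$ has nonzero winding number.

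Suppose that $\Sigma$ has genus zero and only two such curves. Cap its other boundary curves by discs mapped into the boundary circles of the cylinder. We get a map from an annulus to the cylinder that is multiplication by $d$ on $\pi_1$. It lifts to a map of degree one to the $d$-fold cover. Over each of the $d$ lifts of $\Delta$, the components that meet $\frac12\Delta$ have positive degree by (D), and their degrees sum to one. So each has degree one. If every $\Sigma$ in the $i$th shell is of this kind, the conclusion of the proposition holds at $(i,t)$.

It remains to bound the number of other $\Sigma$, independently of $i_1$ and $t$. Take the slice over $\{\rho_{i_1}\le|\mathbf x|\le\rho_{i_0}\}$, with the two radii perturbed so that the length of each boundary is at most a constant times its radius. Cap the boundary curves of zero winding number, and call the result $\hat\Sigma$. It has genus at most $g$ and at most $C$ boundary curves.

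We claim that a boundary curve of some $\Sigma$ with nonzero winding number does not bound a disc in $\hat\Sigma$. If it did, the part of this disc in the slice would have degree zero in the shells at the two ends. By (D) and (P), this part would be confined to a bounded shell at scale $\rho_i$. There $\varphi_2$ is defined, and Stokes' theorem would give winding number zero.

Now fill in the contractible boundary curves of each $\Sigma$. This gives disjoint incompressible subsurfaces of $\hat\Sigma$. Those $\Sigma$ not of the kind considered above give subsurfaces of negative Euler characteristic. So there are at most $2g+C$ of them. Hence at most $2g+C$ indices $i>i_0$ can fail the conclusion at all times near $0$. ∎

### 7.2 Sheets

A regular branch at a point outside $Y$ determines the germ of a smooth Lagrangian disc with a potential. Let $\mathcal S$ be the set of these germs for $\mathcal U$.

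**Lemma 7.2.** *$\mathcal S$ is a Hausdorff surface, properly immersed in the complement of $Y$, and the multiplicity of $[\mathcal U]$ is locally constant on it. Over a compact set that misses $Y$, and for $t$ near $0$, each point of the track determines a component of $\mathcal S$, in a locally constant way.*

*Proof.* Suppose two regular branches at $\mathbf x$ have discs and potentials that agree on open sets accumulating at $\mathbf x$. Then these agree to infinite order at $\mathbf x$. For each branch, the Taylor series of the solutions $h_r$ in (4.1) converge to a formal solution, which is determined by its restriction to $t=0$. So the union of the two branches satisfies (4.1), and by Proposition 4.1 the two germs coincide. This proves the first statement. For the second, cover the compact set by finitely many pieces as in Proposition 4.1. After shrinking them, two such pieces either share a branch or are disjoint at late times. ∎

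We call the component of $\mathcal S$ determined by a point its *label*. Fix a large $i$ as in Proposition 7.1, and work at scale $\rho_i$. By Proposition 6.1 there are open sets with
$$\tfrac18B\subset U\subset\tfrac14B,\qquad\tfrac12\bar B\subset U'\Subset B,$$
whose boundaries are smooth, miss $Y$, and are transverse to $\mathcal S$ and to the slices at the times $t_j$. From now on labels are components of the part of $\mathcal S$ over $\bar U'$.

**Proposition 7.3.** *For $t$ near $0$, the track over $U$ is a disjoint union of pieces, one for each label. The piece with label $\mathcal S_0$ has final cycle $q_0Z$, where $q_0$ is an integer and $Z$ is the current of $\mathcal S_0$ with multiplicity one. If this piece is not empty, $Z$ is a cycle of degree one.*

*Proof. Step 1.* Let $N_j$ be a component of the slice at $t_j$ over $\bar U'$ that meets $\frac14\bar B$. It has degree one. We claim that, over any fixed compact subset of $\frac14\bar B\setminus Y$, it has only one label for large $j$.

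Suppose that it contains two points with different labels. Cover $Y\cap U'$ by finitely many disjoint open sets of diameter less than $\delta$, whose boundaries miss $Y$. For large $j$, labels are locally constant outside these sets. So the closed curves in $N_j$ over their boundaries separate the two points. A minimal separating family has at most $g+1$ curves, and it cuts $N_j$ into two parts.

Let $j\to\infty$ and then $\delta\to0$. The two parts converge to currents whose boundaries in $U'$ lie in finite sets, so they are cycles. Both meet $\frac14\bar B$, by Lemma 2.2. By (D) the total degree is at least two, a contradiction.

The multiplicity of the limit of $N_j$ is locally constant on $\mathcal S$, as one sees on each piece given by Proposition 4.1. Also $\mathcal H^2(Y)=0$. So in $\frac14B$ this limit is a multiple of the current $Z$ of a single label. Since its degree is one, it equals $Z$.

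*Step 2.* Let $V$ be a collar neighbourhood of $\partial U$ whose closure misses $Y$. For $t$ near $0$ consider the following statement.

$(*)_t$: Points of the slice over $V\setminus\bar U$ that are joined by a path over $U\cup V$ have the same label.

Its failure is clearly an open condition on $t$. We show that it is also closed. Labels are constant along paths over $V$, so a path violating $(*)_t$ contains an arc over $\bar U$ whose ends lie over $\partial U$ and have different labels. A limit of such arcs lies in a connected set of the same kind. Each end can be joined, over $V$, to a point outside $\bar U$. Indeed, its local component has positive degree over a disc of $\mathcal S$ transverse to $\partial U$, by Lemma 2.2.

By Step 1, $(*)_{t_j}$ holds for large $j$. Hence $(*)_t$ holds for all $t$ near $0$. No slice has a closed component in $B$, since $\operatorname{Re}\Omega$ is exact there. So every point over $U$ can be joined to a point over $V\setminus\bar U$, and this extends the labels to a locally constant function on the track over $U$. By Step 1, the extension agrees with the original labels over compact subsets of $U\setminus Y$ at late times. Lemma 7.2 now identifies the final cycles. ∎

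### 7.3 Accumulation points

**Lemma 7.4.** *There is a universal $\varepsilon_0>0$ with the following property. Let $Z$ be a Lagrangian integral cycle in a sufficiently small ball $B_r(\mathbf x)$, whose angle oscillates by at most $\varepsilon_0$ and whose mass is at most $\frac32\pi r^2$. Then its mass in $B_{r/2}(\mathbf x)$ is at most $\frac32\pi(r/2)^2$.*

*Proof.* Otherwise a sequence of rescaled counterexamples converges, together with its mass, to a special Lagrangian cycle in the unit ball of $\mathbb C^2$. By the monotonicity formula this cycle is a cone of density $3/2$. But special Lagrangian cones in $\mathbb C^2$ have integer density. ∎

**Lemma 7.5.** *For large $i$, the oscillation of $\theta$ over $\rho_iB\times(t,0)$ exceeds $\varepsilon_0$, however close $t$ is to $0$.*

*Proof.* Suppose not. Let $\mathcal V$ be the piece from Proposition 7.3 that contains the singular branch at $\mathbf x_i$, so that $[\mathcal V]=q_0Z$. A sub-cycle of $W$ near $\mathbf e$ of degree one consists of two half-discs. So for large $i$, the area ratio of $Z$ in a ball about $\mathbf x_i$ of fixed relative size is close to one. By Lemma 7.4 it is at most $3/2$ at all smaller dyadic scales. The tangent flows of $\mathcal V$ at $\mathbf x_i$ are sums of planes, and they equal $q_0$ times a limit of rescalings of $Z$. So these rescalings converge, with their mass, to planes of multiplicity one.

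The tangent flows of the singular branch are therefore multiple planes, of some multiplicity $q$. By Lemma 5.2(i) the branch has a nonzero blow-up, with normalizations $\varepsilon_l$. Let $m_1$ and $m_2$ be the means of $w/\varepsilon_l$ and $(w/\varepsilon_l)^2$ at $t=0$.

The final cycle of the branch is carried by $\mathcal S_0$, on which $w$ is a function. The area of $\mathcal S_0$ lying over base points with more than one preimage tends to zero. Over all other base points, $m_2=m_1^2$. Now $m_1$ is bounded in $L^\infty$, and also in $BV$ because $D\bar w=\bar p$. It tends weakly to zero, so it tends to zero strongly. Hence $m_2\to0$ in $L^1_{\rm loc}$. So the blow-up vanishes at $t=0$, contradicting Lemma 5.1(iii). ∎

**Proposition 7.6.** *The point $\mathbf e$ lies on two distinct planes of $W$. For large $i$, the singular branch at $\mathbf x_i$ has density less than $\Theta_{\mathcal U}(\mathbf x_0)$.*

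*Proof.* If $\mathbf e$ lay on only one plane, then Lemma 2.3(ii) would show that $\theta$ tends uniformly to a constant over $\rho_iB$ at late times. This contradicts Lemma 7.5.

Suppose that the densities are equal along a subsequence. After discarding finitely many terms, the points $\mathbf x_i$ and $\mathbf x_0$ form a uniform set. The pieces of Proposition 7.3 other than $\mathcal V$ have no branch at $\mathbf x_i$. By (P), their final cycles vanish in a ball about $\mathbf x_i$ of fixed relative size. So $[\mathcal U]=q_0Z$ in that ball. In the limit, $W$ is near $\mathbf e$ a multiple of a cycle of degree one. As $W$ is a sum of planes, only one of them passes through $\mathbf e$. This contradicts the first statement. ∎

### 7.4 What about finiteness in general?

Proposition 7.3 holds with no restriction on the angle beyond Definition 2.1. It shows that all but finitely many of the $\mathbf x_i$ lie on sheets of degree one. The small oscillation enters only through Lemma 7.4, which prevents such a sheet from having high density at a much smaller scale.

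We have not excluded the following situation. Three or more planes meet along a line, sheets of degree one are creased along it, and each of infinitely many of these sheets hides a singular point of lower density. This is the only gap between our result and the finiteness asked for by Neves.

### 7.5 The main result

We return to the original time variable.

**Theorem 7.7.** *There is a universal constant $\varepsilon_0>0$ such that the following holds. Let $F:L\times[0,T)\to M$ be a rational, almost calibrated Lagrangian mean curvature flow in a Calabi–Yau surface, as in §2.1, and let $L_T$ be its limit as a current. Then there is a closed countable set $Y\subset M$ with the following properties.*

(i) *Near every point outside $Y$, the current $L_T$ is a finite sum of distinct smooth embedded Lagrangian discs with positive integer multiplicities. Where these multiplicities are all one, the flow is smooth up to time $T$.*

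(ii) *If $\mathbf x$ is an accumulation point of $Y$, then the Gaussian density at $(\mathbf x,T)$ is at least three, some tangent flow at $(\mathbf x,T)$ contains two distinct planes that meet along a line, and the oscillation of $\theta$ exceeds $\varepsilon_0$ in every neighbourhood of $(\mathbf x,T)$.*

(iii) *If $L$ and $M$ are compact, then $Y$ is finite whenever the initial oscillation of $\theta$ is at most $\varepsilon_0$, and also whenever the tangent flows at points of $Y$ are special Lagrangian.*

*Proof.* Let $Y$ be as in Definition 3.4. Part (i) follows from Corollary 4.4, together with White's theorem [W] that a point of Gaussian density one is smooth.

By the second statement of Proposition 7.6, a uniform set with singular branches has no accumulation point, so it is finite. By Corollary 4.4, $Y$ is therefore countable.

Singular branches have density at least two, again by [W]. So (ii) follows from Proposition 7.6 and Lemma 7.5.

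For (iii), the oscillation of $\theta$ does not increase along a closed flow, and two distinct planes with the same angle cannot meet along a line. So in both cases the compact set $Y$ has no accumulation point. ∎

## References

[A] F. J. Almgren, *Almgren's big regularity paper*, World Scientific, 2000.

[B] T. Behrndt, Mean curvature flow of Lagrangian submanifolds with isolated conical singularities, arXiv:1107.4803.

[BDF] C. Brena, C. De Lellis and F. Franceschini, $C^\infty$ rectifiability of stationary varifolds, arXiv:2503.00649.

[C] S. X.-D. Chang, Two-dimensional area minimizing integral currents are classical minimal surfaces, *J. Amer. Math. Soc.* 1 (1988).

[CQZ] S.-C. Chang, H. Qiu and L. Zhang, Two-plane tangent flows and angle concentration for Legendrian and Lagrangian mean curvature flow, arXiv:2612.01630.

[DS] C. De Lellis and E. Spadaro, Regularity of area minimizing currents II: center manifold, *Ann. of Math.* 183 (2016).

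[E] K. Ecker, *Regularity theory for mean curvature flow*, Birkhäuser, 2004.

[EF] L. Escauriaza and F. J. Fernández, Unique continuation for parabolic operators, *Ark. Mat.* 41 (2003).

[HL] X. Han and J. Li, Singularities of symplectic and Lagrangian mean curvature flows, arXiv:math/0611857.

[HW] W. Hurewicz and H. Wallman, *Dimension theory*, Princeton University Press, 1941.

[J] D. Joyce, Conjectures on Bridgeland stability for Fukaya categories of Calabi–Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow, *EMS Surv. Math. Sci.* 2 (2015).

[JLT] D. Joyce, Y.-I. Lee and M.-P. Tsui, Self-similar solutions and translating solitons for Lagrangian mean curvature flow, *J. Differential Geom.* 84 (2010).

[LS] Y. Li and G. Székelyhidi, Singularity formations in Lagrangian mean curvature flow, arXiv:2410.22172.

[LSS] J. D. Lotay, F. Schulze and G. Székelyhidi, Neck pinches along the Lagrangian mean curvature flow of surfaces, arXiv:2208.11054.

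[N1] A. Neves, Singularities of Lagrangian mean curvature flow: zero-Maslov class case, *Invent. Math.* 168 (2007).

[N2] A. Neves, Recent progress on singularities of Lagrangian mean curvature flow, arXiv:1012.2055.

[N3] A. Neves, Finite time singularities for Lagrangian mean curvature flow, *Ann. of Math.* 177 (2013).

[O] OpenAI, A codimension-one bound for the singular set of a stationary integral varifold, preprint, 2026.

[P] C.-C. Poon, Unique continuation for parabolic equations, *Comm. Partial Differential Equations* 21 (1996).

[RT] T. Rivière and G. Tian, The singular set of 1-1 integral currents, *Ann. of Math.* 169 (2009).

[Sm] K. Smoczyk, A canonical way to deform a Lagrangian submanifold, arXiv:dg-ga/9605005.

[Sz] G. Székelyhidi, Generic neck pinch singularities along 2D Lagrangian mean curvature flow, arXiv:2602.15771.

[TY] R. P. Thomas and S.-T. Yau, Special Lagrangians, stable bundles and mean curvature flow, *Comm. Anal. Geom.* 10 (2002).

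[W] B. White, A local regularity theorem for mean curvature flow, *Ann. of Math.* 161 (2005).
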